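\documentclass[11pt]{article}

\usepackage[top=3.2cm,bottom=2.5cm]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage{url}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\bu}{{\mathbf{u}}}
\newcommand{\bv}{{\mathbf{v}}}
\newcommand{\bx}{{\mathbf{x}}}
\newcommand{\by}{{\mathbf{y}}}
\newcommand{\be}{{\mathbf{e}}}
\newcommand{\bA}{{\mathbf{A}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bI}{{\mathbf{I}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On multiscale low-rank approximability of solutions to eigenvalue problems on two-dimensional grids}
\author{Claude}
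\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tensor format is useful for a high-dimensional eigenvalue problem if it approximates the eigenvector and if Rayleigh quotients can be evaluated in it. For nearest neighbor operators with a spectral gap on a chain, tensor trains have both properties. On an $L\times L$ grid, approximability by tensor networks was established only recently, and in a format whose evaluation is intractable in general. We show that the multiscale entanglement renormalization ansatz (MERA) has both properties. Assuming only a gap above a simple smallest eigenvalue, the eigenvector, tensored with three auxiliary copies, is approximated to accuracy $\eps$ by a MERA of rank $\exp(O(\log^4(L/\eps)))$. Consequently, the two-dimensional gapped local Hamiltonian problem has classical certificates that can be checked in quasi-polynomial time. The proof builds on an entropy estimate from recent work of OpenAI. For commuting terms that estimate is not needed, the ranks are polynomial, and the problem with a simple smallest eigenvalue lies in NP.
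\end{abstract}

\section{Introduction}

Two things decide whether a high-dimensional problem can be treated in a low-rank tensor format. The solution has to be close to a tensor with few parameters, and it has to be possible to compute with these parameters. For formats based on trees, such as the tensor train and hierarchical Tucker formats~\cite{Hackbusch}, the second requirement is met automatically. Once the variables interact along a planar grid, it becomes as serious as the first.

We consider the eigenvalue problem
\begin{equation}\label{eq:problem}
\bA\bu=\lambda_1\bu,\qquad \bA=\sum_{\mu}A_\mu+\sum_{\mu\sim\nu}A_{\mu\nu},
\end{equation}
for a tensor $\bu$ of order $d=L^2$ and mode size $N$. The modes are the sites of an $L\times L$ grid, and the self-adjoint terms $A_\mu$ and $A_{\mu\nu}$ act on one site or on two neighboring sites. The smallest eigenvalue $\lambda_1$ is assumed to be simple and separated from the remaining spectrum by a gap that does not depend on $L$.

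Kressner and Uschmajew~\cite{KU} asked what such structure implies for low-rank approximability when $d$ is large. They compared the convergence rate of a fixed-point iteration with its rank growth, and identified the overlap of $\bu$ with rank-one tensors as the main difficulty for eigenvalue problems. For sites arranged in a chain, the question has a satisfactory answer. The eigenvector is approximated by a tensor train of polynomial rank~\cite{Hastings07,AKLV}; see~\cite{Gelss} for linear systems. Since the Rayleigh quotient of a tensor train is easy to evaluate, such an approximation is also a short proof of a nearly sharp upper bound for $\lambda_1$.

On the grid, tree formats need ranks exponential in $L$, and the comparison of convergence rate and rank growth meets a provable obstruction~\cite{Kuwahara}. After results for locally gapped frustration-free operators~\cite{AAG}, two preprints by OpenAI have established an area law~\cite{OAI1} and the approximability of $\bu$ by a projected entangled pair state (PEPS) of polynomial rank~\cite{OAI2}, assuming the gap alone. However, contracting a PEPS is \#P-hard in general~\cite{SWVC}, and \cite{OAI2} explicitly makes no claim on the contraction of its approximants. The available guarantees for efficient evaluation require further assumptions, such as injectivity with a uniform gap~\cite{SBE} or nearly vanishing conditional mutual information~\cite{Kim}.

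Vidal's multiscale entanglement renormalization ansatz (MERA)~\cite{Vidal,EV} is a format in which Rayleigh quotients can always be evaluated. Here it is the approximability that has been in doubt. Exact representations exist for solvable topological models~\cite{AV,KRV}, and there are rigorous approximations for certain free fermion models~\cite{Haegeman}. Swingle and McGreevy~\cite{SM} argued for quasi-polynomial ranks under the hypothesis that systems of sizes $L$ and $2L$ are connected by a gapped path.

We show that the gap of $\bA$ is enough, provided that auxiliary copies of $\bu$ are admitted. There is a MERA $\bv$ of rank $r$ with
\[
\|\bv-\bu\otimes\bar\bu\otimes\bar\bu\otimes\bu\|\le\eps,\qquad r\le\exp\bigl(C\log^2\!L\,\log^2(L/\eps)\bigr).
\]
The copies only raise the mode size to $N^4$, and they are summed over in the Rayleigh quotient. It follows that nearly sharp upper bounds for $\lambda_1$ can be certified in quasi-polynomial time on a classical computer. Without a gap, the same task is QMA-complete~\cite{OT}. For commuting terms, we obtain polynomial ranks and membership in NP for every mode size and interaction range. Earlier results on the commuting case do not need a simple eigenvalue, but they concern two-site terms~\cite{BV}, mode sizes two and three~\cite{Schuch,AKV,IJ}, or terms of a special form~\cite{IJ,BH}.

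Our construction decouples the interior of a square from its surroundings, in such a way that the thin strips left between adjacent squares have low rank. We obtain low rank at first only for reduced density matrices, and only in the trace norm. This norm is too weak as long as the matrices have exponentially small eigenvalues. A rank-one overlap estimate for $\bu\otimes\bar\bu$ allows us to make one eigenvalue large, after which the density matrix itself can serve as the tensor to be approximated. The only result we take from~\cite{OAI1,OAI2} is the entropy estimate quoted as Lemma~\ref{lem:imported}. Our result for gapped operators depends on it, and hence on these preprints. Sections~\ref{sec:framework} and~\ref{sec:commuting} do not.

Section~\ref{sec:framework} derives MERA approximability from two conditions on a tensor, without reference to an operator. Section~\ref{sec:commuting} checks these conditions for commuting terms. Section~\ref{sec:gapped} does so for gapped operators and draws the consequences for eigenvalue bounds.

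\section{Multiscale approximation of tensors with short-range dependence}\label{sec:framework}

Sites are points of $\Z^2$, and distances refer to the maximum norm. Let $\Lambda=\{0,\dots,L-1\}^2$ with $L\ge2$, and $\bH=\bigotimes_\mu H_\mu$, where $H_\mu=\C^N$ for $\mu\in\Lambda$ and $H_\mu=\C$ otherwise. With this convention the boundary of $\Lambda$ needs no separate treatment. A map \emph{acts on} a set of sites if it is the identity on all other factors. The $X$-rank of a tensor is the rank of its unfolding with respect to a set $X$ and its complement $X^c$. As in~\cite{KU}, $\tau_r^{(X)}$ denotes the error of the best approximation of $X$-rank at most $r$.

The operators on $\bH$, with the Hilbert--Schmidt inner product, form a tensor space $\bK$ of mode size $N^2$. The $X$-rank of an element of $\bK$ is its Kronecker rank. In the same way, the operators on $\bK$ form a tensor space $\bM$ of mode size $N^4$. To a unit tensor $\bu\in\bH$ we associate the unit tensors
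\[
\bu_2=\bu\bu^*\in\bK,\qquad \bu_4=\bu_2^{}\bu_2^*\cong\bu\otimes\bar\bu\otimes\bar\bu\otimes\bu\in\bM .
\]
We write $\|\cdot\|$ for the norm of each of these Hilbert spaces, and $\|\cdot\|_1$ for the trace norm. A \emph{contraction} is a linear map of operator norm at most one. In this section, $C$ stands for constants that depend only on $N$.

\subsection{The format}\label{sec:format}

Fix an integer $s\ge1$, and let $J\ge0$ be minimal with $2^Js\ge L$. The \emph{dyadic squares} of level $j$ are the sets $D=2^js\,((a,b)+[0,1)^2)$, indexed by $(a,b)\in\Z^2$. A \emph{MERA of rank $r$} assigns to every dyadic square of level $0\le j\le J$ a Hilbert space of dimension at most $r$, called its register. On level $0$ the register is the full tensor space of the sites in $D$. Squares that miss $\Lambda$ have one-dimensional registers. The represented tensor is obtained from a unit vector in the register of level $J$ containing $\Lambda$, by performing two steps for $j=J-1,\dots,0$.
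\begin{enumerate}[(i)]
\item Each register of level $j+1$ is mapped isometrically into the tensor product of the registers of its four children.
\item For each $(a,b)$, a unitary is applied to the nine registers of level $j$ with indices in $\{2a,2a+1,2a+2\}\times\{2b,2b+1,2b+2\}$. This is done in four rounds, according to the parities of $a$ and $b$.
\end{enumerate}
The format has $O(L^2r^{18})$ parameters. Its basic property~\cite{Vidal} is that $\langle\bv,B\bv\rangle$ can be computed in $r^{O(1)}\log L$ operations if $B$ acts on a set of diameter at most $s$. Indeed, when the maps are undone one at a time, those that do not touch the current support of $B$ cancel against their adjoints. A support of width at most $18$ registers grows to at most $34$ in step~(ii), and shrinks to at most $18$ in step~(i). Hence only boundedly many registers are ever involved at the same time.

\subsection{Assumptions and main estimate}

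Let $\rho_X=\tr_{X^c}\bu\bu^*$ and $S(X)=-\tr\rho_X\log\rho_X$. For disjoint sets, whose unions we denote by juxtaposition, the conditional mutual information is
\[
I(X:Y|Z)=S(XZ)+S(YZ)-S(Z)-S(XYZ),
\]
and $I(X:Y)=I(X:Y|\emptyset)$. It is nonnegative, increasing in $X$ and $Y$, and obeys the chain rule; see~\cite{Watrous} for these and other standard facts. Since $S(X)=S(X^c)$, we have
\begin{equation}\label{eq:pure}
I(X:Y|Z)=I(X:Y)\qquad\text{if }XYZ=\Z^2 .
\end{equation}
We also use the inequality~\cite{CL}
\begin{equation}\label{eq:affinity}
\tr\bigl(\sqrt{\rho_{XY}}\sqrt{\rho_X\otimes\rho_Y}\bigr)\ge e^{-I(X:Y)/2}.
\end{equation}
By Uhlmann's theorem it has the following consequence. If a unit tensor $\bx$ satisfies $I(X:Y)\le\alpha^2$, there is an isometry $W$ from the factors in $(XY)^c$ into an auxiliary space $F\otimes F'$ such that
\begin{equation}\label{eq:split}
\|W\bx-\phi\otimes\phi'\|\le\alpha .
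\end{equation}
Here $\phi$ is a unit vector on the factors in $X$ and $F$, and $\phi'$ is a unit vector on $F'$ and the factors in $Y$.

We divide $\Z^2$ into \emph{blocks} of $w\times w$ sites. For the remainder of this section, all sets are unions of blocks and lengths are measured in blocks. The set $X^+$ consists of $X$ and all blocks that touch it, including those touching at a corner. We impose two conditions on $\bu$, with parameters $0<\eta\le1/2$ and $\kappa\ge0$.
\begin{enumerate}[(i)]
\item \emph{Independence of separated sets:} For every rectangle $X$ and every $Y$ disjoint from $X^+$,
\begin{equation}\label{A1}
I(X:Y)\le\eta^2. \tag{A1}
\end{equation}
\item \emph{Bounded conditional dependence:} For every single block $X$, every $Y$ disjoint from $X^+$, and every $Z$ disjoint from $XY$,
\begin{equation}\label{A2}
I(X:Y|Z)\le\kappa. \tag{A2}
\end{equation}
\end{enumerate}
Note that $\kappa$ need not be small. The entropies of $\bu_2$ are twice those of $\bu$, so $\bu_2$ satisfies~\eqref{A1} with $2\eta$ in place of $\eta$.

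\begin{theorem}\label{th:abstract}
Given~\eqref{A1} and~\eqref{A2}, there is a MERA $\bv\in\bM$ with $s=16w$ and rank $r$ such that
\[
r\le e^{Cw^2}\eta^{-4},\qquad \|\bv-\bu_4\|\le CL^2e^{C\kappa}\eta^{1/4}.
\]
\end{theorem}

The proof occupies the next four subsections.

\subsection{Kronecker ranks of reduced density matrices}

We begin by showing that a reduced density matrix has low Kronecker rank if its two large parts are joined only by a small set. The underlying observation, that shared entanglement produces matrices of bounded factorization norm, is familiar from communication complexity~\cite{LS,SZ}. A related trace norm compression is used in~\cite{OAI2}.

\begin{lemma}\label{lem:kronecker}
Let $X\subseteq X'$, let $Y$ be disjoint from $X'$, and let $Q$ be disjoint from $XY$. Suppose that a unit tensor $\bx$ satisfies $I(X:(X')^c)\le\alpha^2$ and $I(Y:X')\le\alpha^2$, where $0<\alpha\le1$. Let $n_Q$ be the total dimension of the factors in $Q$. Then the reduced density matrix of $\bx$ on $XQY$ is within $5\alpha$, in the trace norm, of an operator of $X$-rank at most $2n_Q^6\alpha^{-2}$.
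\end{lemma}

\begin{proof}
We apply~\eqref{eq:split} twice. This gives isometries $W_1$ and $W_2$ on the disjoint sets $X'\setminus X$ and $(X'Y)^c$, with values in $F_1\otimes F_1'$ and $F_2\otimes F_2'$. It also gives unit vectors $\phi_1$ on $XF_1$ and $\phi_2$ on $YF_2$. Projecting $W_1W_2\bx$ onto $\phi_1\otimes\phi_2$ changes it by at most $2\alpha$. Hence there is $\by\in F_1'\otimes F_2'$ with $\|\by\|\le1$ such that
\[
\bx_0=W_1^*W_2^*(\phi_1\otimes\by\otimes\phi_2)
\]
satisfies $\|\bx-\bx_0\|\le2\alpha$. The reduced matrices of $\bx$ and $\bx_0$ differ by at most $4\alpha$ in the trace norm.

The reduced matrix of $\bx_0$ equals $\sum_g M_g\otimes g^*$, where $g$ runs through the $n_Q^2$ matrix units on $Q$, and $\tr(M_gB)=\langle\bx_0,(B\otimes g)\bx_0\rangle$ for operators $B$ on $XY$. Fix $g$ and write $g=g_1\otimes g_2$, with $g_1$ on $Q\cap X'$ and $g_2$ on $Q\setminus X'$. The operators $G_i=W_i^{}g_i^{}W_i^*$ are contractions. Take singular value decompositions
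\[
\phi_1=\sum_k\sqrt{p_k}\,e_k\otimes e_k',\qquad \phi_2=\sum_m\sqrt{q_m}\,f_m\otimes f_m'
\]
with positive $p_k,q_m$. Using partial inner products, define operators on $F_1'$ and $F_2'$ by
\[
a_{kl}=\phi_1^*(e_ke_l^*\otimes G_1)\phi_1,\qquad b_{mn}=\phi_2^*(f_mf_n^*\otimes G_2)\phi_2 .
\]
The operator $M_g$ is supported on the span of the $e_k\otimes f_m$, and its entries are
\begin{equation}\label{eq:gram}
h_{kl,mn}=\tr\bigl(M_g(e_ke_l^*\otimes f_mf_n^*)\bigr)=\langle a_{kl}^*\by,b_{mn}\by\rangle=\langle b_{mn}^*\by,a_{kl}\by\rangle .
\end{equation}
The vector $p_k^{-1/2}a_{kl}\by$ is the coefficient of $e_l\otimes e_k'$ in $G_1(\phi_1\otimes\by)$. By Bessel's inequality, and by the same argument for $G_1^*$,
\[
\sum_{k,l}p_k^{-1}\|a_{kl}\by\|^2\le1,\qquad \sum_{k,l}p_l^{-1}\|a_{kl}^*\by\|^2\le1 .
\]
Analogous bounds hold for $b_{mn}$.

Now consider the matrix with row index $(k,l)$, column index $(m,n)$, and entries
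\[
H(z)_{kl,mn}=(p_lq_m)^{-(1-z)/2}(p_kq_n)^{-z/2}\,h_{kl,mn}.
\]
The two expressions in~\eqref{eq:gram} write $H(0)$ and $H(1)$, respectively, as products of two matrices of Frobenius norm at most one. Both therefore have trace norm at most one. Changing the imaginary part of $z$ only multiplies rows and columns by phases. The three lines theorem gives $\|H(1/2)\|_1\le1$.

Consequently, $H(1/2)$ has a rank-$R$ approximation with Frobenius error at most $R^{-1/2}$. This matrix is an unfolding of $\sigma^{-1/4}M_g\sigma^{-1/4}$, where $\sigma=\operatorname{diag}(p)\otimes\operatorname{diag}(q)$. Since $\tr\sigma=1$, H\"older's inequality yields $\|\sigma^{1/4}B\sigma^{1/4}\|_1\le\|B\|$. So $M_g$ is within $R^{-1/2}$, in the trace norm, of an operator of $X$-rank at most $R$. Choosing $R=\lceil n_Q^4\alpha^{-2}\rceil$ and summing over $g$ proves the claim.
\end{proof}

\subsection{Rank-one overlap along a loop}\label{sec:loop}

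In units of blocks, a dyadic square $D$ of level $j$ has side length $\ell=2^{j+4}$. We call $P=D+(6,6)$ a \emph{shifted square}, and refer to its corners and sides as \emph{vertices} and \emph{edges} of level $j$. Shifted squares of different levels are nested in the same way as the dyadic ones. For a vertex $v$ and the horizontal edge $e$ from $v$ to $v+(\ell,0)$, we put
\[
Q_v=v+[-6,6)^2,\qquad E_e=v+[6,\ell-6)\times[-4,4).
\]
For vertical edges the coordinates are exchanged. Finally, $P_k$ is the square that remains when the $k$ outermost layers of blocks are removed from $P$.

Let $P$ have level at least one. We want to cut $\bu_2$ along the loop $P_2\setminus P_3$. Deleting from this loop the patches $Q_v$ at the four corners and the four side midpoints of $P$ leaves eight straight segments $S_1,\dots,S_8$. The sets $S_1^+,\dots,S_8^+$ are pairwise disjoint. We enumerate the remaining single blocks of the loop as $S_9,\dots,S_m$, so that $m$ is bounded by an absolute constant. All $S_i^+$ lie in $P_1\setminus P_4$.

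Fix an elementary tensor $\be\in\bK$ with unit factors, and let $\be_X$ be the product of its factors in $X$. For contractions $V_i$ on $\bK$ acting on $S_i^+$, put $V=V_m\cdots V_1$ and
\begin{equation}\label{eq:Phi}
\Phi_P(\bx)=\tr_{P_2}(V\bx V^*)\otimes\be_{P_2}^{}\be_{P_2}^*,\qquad \bx\in\bM .
\end{equation}
The map $\Phi_P$ acts on $P_1$. It is completely positive and does not increase the trace, so it does not increase the trace norm. We choose the $V_i$ as adjoints of rotated Petz isometries, and follow the interpolation argument of Wilde~\cite{Wilde}.

\begin{lemma}\label{lem:loop}
The contractions $V_i$ can be chosen such that $\|\Phi_P(\bu_4)\|\ge\theta:=e^{-C(1+\kappa)}$.
\end{lemma}

\begin{proof}
Let $Y_i=(S_1\cdots S_i)^c$ and $B_i=S_i^+\cap Y_i$. Taking powers of density matrices on their supports, define
\[
K_i(z)=\rho_{B_i}^{-z}\,\rho_{B_iS_i}^{z},\qquad V_i\bx=\tr_{S_i}\bigl(K_i(z)\bx\bigr)\otimes\be_{S_i},\qquad \bx\in\bK .
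\]
For $\operatorname{Re}z=1/2$, the operator $\tr_{S_i}(K_i^{}K_i^*)$ is the support projection of $\rho_{B_i}$. Hence $\by\mapsto K_i^*(\by\otimes I_{S_i})$ is a contraction in the Hilbert--Schmidt norm. Its adjoint is $\bx\mapsto\tr_{S_i}(K_i\bx)$, so $V_i$ is a contraction as well.

We have $Y_m=P_3\cup P_2^c$. Put $\sigma=\rho_{P_3}\otimes\rho_{P_2^c}$ and
\[
f(z)=\langle\bu,\sigma^zK_m(z)\cdots K_1(z)\bu\rangle .
\]
This function is entire, bounded on vertical strips, and bounded by one on the imaginary axis. All the support projections fix $\bu$. Therefore $f(0)=1$ and
\begin{align*}
-f'(0)&=S(P_3)+S(P_2^c)+\sum_{i}\bigl(S(B_iS_i)-S(B_i)\bigr)\\
&=I(P_3:P_2^c)+\sum_{i}I(S_i:Y_i\setminus B_i\,|\,B_i).
\end{align*}
In the second line we subtracted the telescoping sum $S(Y_m)+\sum_i(S(Y_iS_i)-S(Y_i))=0$. The first term is at most $\eta^2$ by~\eqref{A1}. For $i\le8$ we have $B_i=S_i^+\setminus S_i$, so that monotonicity, \eqref{eq:pure}, and~\eqref{A1} bound the $i$th summand by $I(S_i:(S_i^+)^c)\le\eta^2$. For $i>8$ the summand is at most $\kappa$ by~\eqref{A2}. Thus $-f'(0)\le C(1+\kappa)$.

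Let $f_*$ be the supremum of $|f|$ on the line $\operatorname{Re}z=1/2$. The three lines theorem gives $|f(t/2)|\le f_*^{\,t}$ for $0<t<1$. Letting $t\to0$, we find $\log f_*\ge f'(0)/2$. We fix $z$ on this line with $|f(z)|\ge f_*/2$.

Since $K_i$ acts only on sites outside $S_1\cdots S_{i-1}$, we have
\[
f(z)=\bigl\langle\rho_{P_3}^{\bar z}\otimes\be_{P_2\setminus P_3}\otimes\rho_{P_2^c}^{\bar z},\;V\bu_2\bigr\rangle_{\bK}.
\]
The first argument is a unit tensor of $P_2$-rank one. Hence the corresponding unfolding of $V\bu_2$ has a singular value of size at least $|f(z)|$, and $\Phi_P(\bu_4)$ has an eigenvalue of size at least $|f(z)|^2$.
\end{proof}

\subsection{Disentangling by unitaries}

The maps $\Phi_P$ are far from unitary on $\bM$. On the particular tensor $\bu_4$, however, they can be replaced by unitaries. This is an instance of the disentangling principle of~\cite{BPT}. From now on, let $\beta=\sqrt\eta/\theta^2$.

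\begin{lemma}\label{lem:unitary}
For every shifted square $P$ of level at least one, there are a unitary $U_P$ on $\bM$, acting on $P$, and a number $\nu_P\ge\theta$ such that
\[
\Bigl\|U_P\bu_4-\frac{\Phi_P(\bu_4)}{\nu_P}\Bigr\|\le C\beta,\qquad
\Bigl\|U_PU_{P'}\bu_4-\frac{\Phi_P\Phi_{P'}(\bu_4)}{\nu_P\nu_{P'}}\Bigr\|\le C\beta
\]
whenever $P$ and $P'$ are disjoint.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:split} to $\bu_2$ with $X=P_1$, $Y=P^c$, and $\alpha=2\eta$. The contraction $\Gamma_P=W^*(\phi\phi^*\otimes I)W$ acts on $P$ and satisfies $\|\Gamma_P\bu_2-\bu_2\|\le2\eta$. Let $\xi=\Phi_P(\phi\phi^*)$. Since $W$ and $\Phi_P$ act on disjoint sets,
\begin{equation}\label{eq:sandwich}
\Phi_P(\Gamma_P\bx\Gamma_P)=W^*\bigl(\xi\otimes\phi^*W\bx W^*\phi\bigr)W\qquad\text{for all }\bx\in\bM .
\end{equation}
For the same reason, $\|W\Phi_P(\bu_4)W^*-\xi\otimes\phi'\phi'^*\|_1\le4\eta$. It follows that
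\[
\|\xi\|\le\nu_P:=\|\Phi_P(\bu_4)\|+4\eta .
\]
By~\eqref{eq:sandwich}, the map $T_P\bx=\nu_P^{-1}\Phi_P(\Gamma_P\bx\Gamma_P)$ is a contraction on $\bM$. The trace norm dominates $\|\cdot\|$ and is not increased by $\Phi_P$ and $\Phi_{P'}$. Therefore
\begin{equation}\label{eq:T}
\|\nu_PT_P\bu_4-\Phi_P(\bu_4)\|\le4\eta,\qquad
\|\nu_P\nu_{P'}T_PT_{P'}\bu_4-\Phi_P\Phi_{P'}(\bu_4)\|\le8\eta .
\end{equation}
In particular, $\|T_P\bu_4\|\ge1-8\eta/\theta$.

If a contraction has the polar decomposition $T=U|T|$ with an isometry $U$, then
\begin{equation}\label{eq:polar}
\|(U-T)\bx\|^2=\|(I-|T|)\bx\|^2\le\|\bx\|^2-\|T\bx\|^2 .
\end{equation}
Let $U_P$ be a unitary polar factor of $T_P$ acting on $P$. Then $\|(U_P-T_P)\bu_4\|\le4\sqrt{\eta/\theta}$. Maps on disjoint squares commute, so $\|(U_PU_{P'}-T_PT_{P'})\bu_4\|\le8\sqrt{\eta/\theta}$. Together with~\eqref{eq:T} this gives both estimates.
\end{proof}

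We set $U_P=I$ if $P$ has level zero or misses $\Lambda$. For a partition $\mathcal P$ of the plane into shifted squares, let
\[
\bu_{\mathcal P}=\Bigl(\prod_{P\in\mathcal P}U_P\Bigr)\bu_4 .
\]
Approximating $\bu_4$ with respect to a dyadic square may require a rank that is exponential in the perimeter. The next lemma shows that the unitaries remove this dependence.

\begin{lemma}\label{lem:register}
There is $r\le e^{Cw^2}\eta^{-4}$ with the following property. If $\mathcal P$ consists of squares of levels $j$ and $j+1$, then every dyadic square $D$ of level $j$ satisfies $\tau_r^{(D)}(\bu_{\mathcal P})\le C\beta$.
\end{lemma}

\begin{proof}
We take $r\ge N^{1024w^2}$, which bounds the full dimension of a square of level zero. This settles $j=0$. Let $j\ge1$.

First consider an edge $e$ of level $j$, with endpoints $v$ and $v'$, that lies between two squares $P,P'\in\mathcal P$. We split $G=(P_4\cup P_4')^c$ into
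\[
X=E_e,\qquad Q=G\cap(Q_v\cup Q_{v'}),\qquad Y=G\setminus XQ .
\]
Every block of $(X^+)^+$ belongs to $X$, $Q_v$, $Q_{v'}$, $P_4$, or $P_4'$. Hence $Y$ is disjoint from $(X^+)^+$. By~\eqref{A1}, Lemma~\ref{lem:kronecker} applies to $\bu_2$ with $X'=X^+$, $\alpha=2\eta$, and $n_Q\le e^{Cw^2}$. The reduced matrix of $\bu_2$ on $G$ is thus within $10\eta$, in the trace norm, of an operator of $X$-rank at most $e^{Cw^2}\eta^{-2}$.

By~\eqref{eq:Phi}, $\Phi_P\Phi_{P'}(\bu_4)$ is obtained from this reduced matrix by conjugating with the maps $V_i$ of both squares and then applying maps on single sites. None of the sets $S_i^+$ meets both $X$ and $Y$. For a single block $S_i$, this holds because $Y$ avoids $(X^+)^+$. If $S_i$ is a segment and $S_i^+$ meets $X$, then $S_i$ runs along $e$ and $S_i^+\subseteq XQ$, because $v$ and $v'$ are corners or side midpoints of both squares. Each $V_i$ therefore acts on $XQ$ or on $QY$, and has $X$-rank at most $n_Q^2$. The number of these maps is bounded, and the trace norm error does not grow. Lemma~\ref{lem:unitary} now gives
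\begin{equation}\label{eq:edge}
\tau_{r_0}^{(E_e)}(\bu_{\mathcal P})=\tau_{r_0}^{(E_e)}(U_PU_{P'}\bu_4)\le C\beta,\qquad r_0\le e^{Cw^2}\eta^{-2}.
\end{equation}
The equality holds because all other unitaries act outside $E_e$.

Next, $\Phi_P(\bu_4)$ is elementary on $P_2$. By Lemma~\ref{lem:unitary},
\begin{equation}\label{eq:face}
\tau_1^{(Z)}(\bu_{\mathcal P})\le C\beta\qquad\text{for }Z\subseteq P_2,\ P\in\mathcal P .
\end{equation}

The square $D$ is the disjoint union of one patch $Q_v$, two strips $E_e$, and a remainder that lies in at most four of the sets $P_2$ with $P\in\mathcal P$. A strip is covered by~\eqref{eq:edge}, unless its edge runs through the interior of a square $P\in\mathcal P$ of level $j+1$. In that case it lies in $P_2$ and is covered by~\eqref{eq:face}. We project each of these pieces onto its dominant singular vectors and leave $Q_v$ as it is. The errors add up to at most $C\beta$, and the result has $D$-rank at most $e^{Cw^2}r_0^2$.
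\end{proof}

\subsection{Assembling the network}

\begin{proof}[Proof of Theorem~\ref{th:abstract}]
We may assume $\beta\le1$, since otherwise the error bound is trivial. Start from the partition into shifted squares of level $J$. For $j=J-1,\dots,0$, replace the squares of level $j+1$ by their children, one at a time, in the order of the four rounds in Section~\ref{sec:format}. Replacing $P$ multiplies $\bu_{\mathcal P}$ by the unitary
\[
\widetilde U_P=\Bigl(\prod_{P'\text{ child of }P}U_{P'}\Bigr)U_P^* .
\]
It acts on $P$, and hence on the nine dyadic squares of level $j$ named in step~(ii) of the format. The last partition yields $\bu_{\mathcal P}=\bu_4$.

We run this process with truncations. The register of a dyadic square $D$ is identified with a subspace of the tensor space $\bM_D$ of its sites, of dimension exactly $\min(r,\dim\bM_D)$. On level $J$, the subspace is chosen to contain the initial tensor $\bx_0=\bu_{\mathcal P}$. In step~(i), we project onto dominant singular subspaces of the current $\bu_{\mathcal P}$ for the four children. In step~(ii), we apply $\widetilde U_P$ and project onto dominant singular subspaces of the new $\bu_{\mathcal P}$ for the nine squares. The subspaces of untouched registers are kept.

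Omitting the steps that involve no site of $\Lambda$, we obtain $n\le CL^2$ contractions $T_1,\dots,T_n$ between registers. Let $\bx_i=T_i\bx_{i-1}$. By Lemma~\ref{lem:register}, each step increases the distance between $\bx_i$ and the current $\bu_{\mathcal P}$ by at most $C\beta$. Hence $\|\bx_n-\bu_4\|\le Cn\beta$.

By the choice of dimensions, $T_i$ has a polar factor $W_i$ that is an isometry in step~(i) and a unitary in step~(ii). Thus $\bv=W_n\cdots W_1\bx_0$ is a MERA of rank $r$. Using~\eqref{eq:polar} and the Cauchy--Schwarz inequality,
\[
\|\bv-\bx_n\|\le\sum_{i=1}^n\|(W_i-T_i)\bx_{i-1}\|\le\sqrt{n\,(1-\|\bx_n\|^2)}\le Cn\sqrt\beta .
\]
Since $\sqrt\beta=\eta^{1/4}/\theta$, the assertion follows.
\end{proof}

\section{Eigenvalue problems with commuting terms}\label{sec:commuting}

As a first application, let $\bA=\sum_kA_k$ with pairwise commuting self-adjoint terms, each acting on a set of diameter at most $w$. Distances are again measured in sites. No translation invariance is assumed, and the size of the gap plays no role.

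\begin{theorem}\label{th:commuting}
Suppose that the smallest eigenvalue of such an operator is simple, with unit eigenvector $\bu$. Then for every $0<\eps\le1/2$ there is a MERA $\bv$ with $\|\bv-\bu_4\|\le\eps$ and rank
\[
r\le C\,(L^2/\eps)^{16},
\]
where $C$ depends only on $N$ and $w$.
\end{theorem}

\begin{proof}
We use the standard argument for exact independence; see, e.g.,~\cite{BPT}. Since $\lambda_1$ is simple, $\bu$ is an eigenvector of every $A_k$. Let $\Pi_k$ be the corresponding spectral projection. The range of $\prod_k\Pi_k$ consists of eigenvectors for $\lambda_1$, so this product equals $\bu\bu^*$.

Let $B$ act on $X$ and $B'$ on $Y$, where $\dist(X,Y)>w$. Let $\Pi'$ be the product of those $\Pi_k$ that touch $X$, and $\Pi$ the product of the others. Then $\Pi$ commutes with $B$ and $\Pi'$ commutes with $B'$. Hence
\[
\langle\bu,BB'\bu\rangle=\langle\bu,B\,\Pi\Pi'B'\bu\rangle=\langle\bu,B\bu\rangle\langle\bu,B'\bu\rangle .
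\]
This means $I(X:Y)=0$, so~\eqref{A1} holds for every $\eta$. Condition~\eqref{A2} holds with the dimension bound $\kappa=2w^2\log N$. We apply Theorem~\ref{th:abstract} with $\eta=(\eps/(CL^2))^4$.
\end{proof}

\section{Eigenvalue problems with a spectral gap}\label{sec:gapped}

We return to~\eqref{eq:problem}, with arbitrary terms of operator norm at most one. Our assumption is
\begin{equation}\label{eq:gap}
\bA-\lambda_1\bI\ge\delta\,(\bI-\bu\bu^*)
\end{equation}
for some $\delta>0$. From here on, the constants $C,c>0$ may depend on $N$ and $\delta$, but not on $L$ or on the individual terms. The main result of this paper is the following.

\begin{theorem}\label{th:main}
Given~\eqref{eq:gap}, for every $0<\eps\le1/2$ there is a MERA $\bv$ with $\|\bv-\bu_4\|\le\eps$ and rank
\[
r\le\exp\bigl(C\log^2\!L\,\log^2(L/\eps)\bigr).
\]
\end{theorem}

In contrast to Section~\ref{sec:commuting}, the dimension bound for $\kappa$ is of no use here. Correlations decay only exponentially with the distance, so $\eta$ cannot compensate a factor $e^{Cw^2}$. We rely instead on the following result. It is the lemma ``Conditional information of one cell'' in~\cite[Section~3.2]{OAI2}, with the separation constant there set to $1/16$.

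\begin{lemma}[\cite{OAI2}]\label{lem:imported}
Assume~\eqref{eq:gap}, and tile the plane by a grid of squares of side $b\ge1$. Let $X$ be one square, $Z$ a union of other squares, and $Y$ a set of sites disjoint from $Z$ with $\dist(X,Y)>b/8$. Then
\[
I(X:Y|Z)\le\kappa(b):=C_1(1+\log b)^K,
\]
where $C_1,K>0$ depend only on $N$ and $\delta$.
\end{lemma}

It suffices that $Z$ contains or avoids each of the eight squares around $X$. Indeed, moving the more distant part of $Z$ to $Y$ does not decrease $I(X:Y|Z)$, by the chain rule. Of the bound itself we only use $\kappa(b)\le Cb^{1/4}$.

\subsection{The problem of thin separation}

Lemma~\ref{lem:imported} provides~\eqref{A2}. Condition~\eqref{A1} asks for more than the separation estimates in~\cite{OAI2}, because the distance between $X$ and $Y$ has to be polylogarithmic along the entire boundary of a large rectangle. We obtain it by doubling the rectangle repeatedly and using the gap to remove the information gained in each step. The next lemma performs this removal. It rests on the filtering argument of Hastings~\cite{Hastings06,Hastings07}, and a statement of the same kind is used in~\cite[Section~3.3]{OAI2}. We denote by $X^R$ the set of sites within distance $R$ of $X$.

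\begin{lemma}\label{lem:amplify}
If $R\ge1$ is an integer and $\dist(X^R,Y^R)\ge2$, then
\[
I(X:Y)\le CL^4\exp\bigl(I(X^R:Y^R)/4-cR\bigr).
\]
\end{lemma}

\begin{proof}
Let $B$ be a self-adjoint contraction acting on $XY$, and let $\bA_R$ be the sum of the terms acting on $X^RY^R$. The Lieb--Robinson bound~\cite{LR,NOS} shows that $e^{it\bA}Be^{-it\bA}$ and $e^{it\bA_R}Be^{-it\bA_R}$ differ by at most $CL^4e^{\omega|t|-R}$ in operator norm, with an absolute constant $\omega$. Let $\gamma$ be the centered Gaussian density of variance $R/\omega^2$, and put
\[
\widetilde B=\int\gamma(t)\,e^{it\bA_R}Be^{-it\bA_R}\,dt .
\]
Replacing $\bA_R$ by $\bA$ changes this operator by at most $CL^4e^{-R/2}$. After the replacement, it maps $\bu$ to $\exp(-R(\bA-\lambda_1\bI)^2/(2\omega^2))B\bu$. With $\rho=\rho_{X^RY^R}$, the gap~\eqref{eq:gap} therefore gives
\begin{equation}\label{eq:sharp}
\|(\widetilde B-\tr(\rho B))\sqrt\rho\,\|=\|(\widetilde B-\langle\bu,B\bu\rangle)\bu\|\le CL^4e^{-cR}.
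\end{equation}

We repeat the argument for $\bA\otimes\bI+\bI\otimes\bA$, which has the same gap, and let $B$ act on $X$ in the first copy and on $Y$ in the second. No term meets both $X^R$ and $Y^R$, so the same operator $\widetilde B$ results. Hence~\eqref{eq:sharp} also holds with $\sigma=\rho_{X^R}\otimes\rho_{Y^R}$ in place of $\rho$. Evaluating $\langle\sqrt\sigma,\widetilde B\sqrt\rho\rangle$ with each of the two estimates, we find
\[
|\tr((\rho-\sigma)B)|\cdot\tr(\sqrt\sigma\sqrt\rho)\le CL^4e^{-cR}.
\]
By~\eqref{eq:affinity}, $\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\le CL^4\exp(I(X^R:Y^R)/2-cR)$. Fannes' inequality bounds $I(X:Y)$ by $CL^2$ times the square root of this trace norm.
\end{proof}

\begin{lemma}\label{lem:thin}
For every $0<\eta\le1/2$ there is an integer $w\le C\log L\,\log(L/\eta)$ such that $I(X:Y)\le\eta^2$ whenever $X$ is a rectangle with both sides at least $w$ and $\dist(X,Y)>w$.
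\end{lemma}

\begin{proof}
With a constant $C_2\ge1$ to be chosen, set
\[
m=\lceil\log_2L\rceil,\qquad R=\lceil C_2\log(L/\eta)\rceil,\qquad w=4R(2m+1),\qquad w_k=\frac w2+2R(k+1).
\]
Thus $w_{-1}=w/2$ and $w_{2m}=w$. For $0\le a,b\le m$ and $k=a+b$, we say that a rectangle has \emph{type} $(a,b)$ if both sides are at least $w$, its width is at most $2^{a+4}w-2Rk$, and its height is at most $2^{b+4}w-2Rk$. We show by induction on $k$ that
\begin{equation}\label{eq:induction}
I(X:Y)\le\eta^2\qquad\text{if $X$ has type $(a,b)$ and $\dist(X,Y)>w_k$.}
\end{equation}
This proves the lemma: a rectangle that meets $\Lambda$ may be replaced by its intersection with $\Lambda^w$, which has type $(m,m)$.

Put $X'=X^R$ and $Y'=Y^R$, so that $\dist(X',Y')>w_{k-1}\ge w/2$. It suffices to prove
\begin{equation}\label{eq:coarse}
I(X':Y')\le68^2\kappa(4w)+3 .
\end{equation}
Indeed, the right-hand side is at most $CC_2^{1/4}\log(L/\eta)$ with $C$ independent of $C_2$. For large $C_2$, Lemma~\ref{lem:amplify} then yields~\eqref{eq:induction}.

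For $k=0$, we cover $X'$ by at most $68^2$ grid squares of side $w/4$ that meet it. The chain rule and Lemma~\ref{lem:imported} give~\eqref{eq:coarse}.

For $k\ge1$ we may assume $a\ge1$, by symmetry. We may also assume that $X$ is not of type $(a-1,b)$, so its width exceeds $15w$. Let $h$ be the height of $X'$. We cut $X'$ into a left part $X_1$, a central vertical strip $Z$, and a right part $X_2$. The strip is given width $h$ if $h\le4w$, and width $w$ otherwise. Both $X_1$ and $X_2$ have type $(a-1,b)$ and width at least $5w$, and $\dist(X_1,X_2)>w$. By induction,
\[
I(X_1X_2:Y')\le I(X_1:Y')+I(X_2:X_1Y')\le2\eta^2 .
\]
If $h\le4w$, then $Z$ is a square and $I(Z:Y'|X_1X_2)\le\kappa(4w)$ by Lemma~\ref{lem:imported}. If $h>4w$, we first add the top and the bottom $w\times w$ square of $Z$, each at a cost of at most $\kappa(w)$. The rest $Z_0$ of the strip has type $(a-1,b)$ and distance greater than $w$ from $(X')^c$. As in the two-family argument of~\cite{OAI1,OAI2}, we use~\eqref{eq:pure} for this last piece:
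\[
I(Z_0:Y'\,|\,X'\setminus Z_0)\le I(Z_0:(X')^c\,|\,X'\setminus Z_0)=I(Z_0:(X')^c)\le\eta^2 .
\]
In both cases, the chain rule gives~\eqref{eq:coarse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
With the block size $w$ from Lemma~\ref{lem:thin}, condition~\eqref{A1} holds. Lemma~\ref{lem:imported} gives~\eqref{A2} with $\kappa\le Cw^{1/4}\le C\log^{1/2}(L/\eta)$. Hence $e^{C\kappa}\le C(L/\eta)^{1/8}$, and the error in Theorem~\ref{th:abstract} is at most $CL^3\eta^{1/8}$. We choose $\eta=(\eps/(CL^3))^8$. Then $w\le C\log L\,\log(L/\eps)$, and the rank bound follows.
\end{proof}

\subsection{Certified eigenvalue bounds}

Let $\bA$ act on the first of the four copies of $\bH$ in $\bM$. Every MERA $\bv\in\bM$ is a unit tensor, so $\langle\bv,\bA\bv\rangle\ge\lambda_1$. This bound can be computed, and by Theorem~\ref{th:main} it can be made nearly sharp. In the next statement, the terms of $\bA$ have rational real and imaginary parts, and polynomial factors in the input length are suppressed.

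\begin{corollary}\label{cor:certificate}
For fixed $N$ and $\delta$, there is a deterministic classical algorithm that receives $\bA$, rational numbers $a$ and $0<\eps\le1/2$, and a certificate. It runs in time $\exp(O(\log^4(L/\eps)))$ and has the following properties.
\begin{enumerate}[(i)]
\item If~\eqref{eq:gap} holds and $\lambda_1\le a$, then some certificate is accepted.
\item If $\lambda_1\ge a+\eps$, then no certificate is accepted, whether or not~\eqref{eq:gap} holds.
\end{enumerate}
For the operators of Theorem~\ref{th:commuting}, with fixed $w$ and $O(L^2)$ terms of norm at most one, the same holds with running time polynomial in $L/\eps$, and with simplicity of $\lambda_1$ in place of~\eqref{eq:gap}.
\end{corollary}

\begin{proof}
The certificate lists the maps $W$ of a MERA with rational entries. The algorithm checks $\|W^*W-I\|\le\eps':=\eps/(CL^3)$ for each of them, including the top vector. It then evaluates each term of $\bA$ as described in Section~\ref{sec:format}, and accepts if the sum is at most $a+\eps/2$.

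Replacing every $W$ by its polar factor gives an exact MERA. Each evaluation involves $O(\log L)$ maps, so the sum changes by $O(\eps'L^2\log L)$, which is at most $\eps/4$ for large $C$. The computed sum is therefore at least $\lambda_1-\eps/4$, which proves~(ii). For~(i), take the MERA of Theorem~\ref{th:main} or Theorem~\ref{th:commuting} with accuracy $\eps/(CL^2)$, and round its entries to $O(\log(rL/\eps))$ bits.
\end{proof}

At inverse polynomial precision, the gapped local Hamiltonian problem on the square grid is thus solvable in nondeterministic quasi-polynomial time. In particular, it is not QMA-hard unless every problem in QMA has classical certificates of this kind. The commuting problem with a simple smallest eigenvalue lies in NP.

\section{Conclusions}

For nearest neighbor eigenvalue problems on a square grid, a spectral gap implies approximability in a tensor format that can also be evaluated. Up to the difference between polynomial and quasi-polynomial cost, the MERA therefore does for the grid what the tensor train does for the chain.

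Our results concern existence and verification. The constants are much too large for practical estimates, and a fast method for finding the tensors cannot be expected in general, since diagonal operators on the grid already encode NP-hard problems~\cite{Abrahamsen}. We do not know whether the ranks in Theorem~\ref{th:main} can be made polynomial, or whether the auxiliary copies can be avoided. Multiple smallest eigenvalues are not covered, even for commuting terms. Neither are three-dimensional grids, for which we know of no analogue of Lemma~\ref{lem:imported}.

\end{document}
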